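\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,total={6.6in,9.7in}]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\fl}[1]{\left\lfloor #1\right\rfloor}

\title[A Yang--Yau inequality for all eigenvalues]{A Yang--Yau Inequality for All Eigenvalues and the Optimal Genus--Index Bound for Minimal Surfaces}
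\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53A10, 58J50; Secondary 30F10, 55M20}

\begin{document}

\begin{abstract}
We prove that any $k$ nonatomic signed measures on a closed Riemann surface of genus $\gamma$ are balanced simultaneously by a holomorphic map to the two-sphere of degree at most $\lfloor(3k+\gamma)/2\rfloor$, and that this degree is optimal for $k\le\gamma+1$. The Yang--Yau inequality thereby extends to the whole spectrum:
\[
\lambda_k\Area\le 8\pi\fl{\frac{3k+\gamma}{2}}.
\]
For closed connected orientable two-sided minimal immersions in three-manifolds of positive Ricci curvature, we obtain $\gamma(\Sigma)\le3\Ind(\Sigma)$. The constant is optimal, which answers a question of Caniato. We also show that, in every genus, the supremum of $\lambda_k\Area$ is asymptotic to $8\pi k$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

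Upper bounds for eigenvalues and lower bounds for Morse indices are proved by exhibiting test functions, and on a surface the most efficient ones come from complex analysis. The three components of a holomorphic map $u$ to the unit sphere have squares adding up to one, and their total energy is $8\pi\deg u$ for every conformal metric. Hersch \cite{Her70} and Yang--Yau \cite{YY80} made these components orthogonal to one given function by composing with a M\"obius transformation. The M\"obius group has no parameters left for a second function, so the method has served mainly for the first eigenvalue and for minimal surfaces of index one. In this paper we remove that restriction. We find holomorphic maps to the sphere that are exactly orthogonal to any number of given functions, with a degree bound that is optimal in the range relevant to genus estimates. As a result, the classical inequalities for the first eigenvalue and for index one extend to all eigenvalues and all indices.

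Let $\iota:\Sigma\to(M^3,\bar g)$ be a minimal immersion of a closed surface. It is \emph{two-sided} if it has a global unit normal $\nu$. Its \emph{Morse index} $\Ind(\Sigma)$ is then the number of negative eigenvalues, with multiplicity, of the form
\[
f\longmapsto\int_\Sigma\bigl(|\nabla f|^2-(|A_\Sigma|^2+\Ric_M(\nu,\nu))f^2\bigr)\,\omega_\Sigma .
\]
Here $A_\Sigma$ is the second fundamental form and $\omega_\Sigma$ is the induced area form. We denote by $\gamma(\Sigma)$ the genus of a connected orientable surface and by $R_M$ the scalar curvature of $M$.

At index zero, the relation between ambient curvature and genus was found by Schoen--Yau \cite{SY79} and Fischer-Colbrie--Schoen \cite{FCS80}. At index one, the balancing argument above shows that the genus is at most three in positive Ricci curvature \cite{Yau87}. Ros extended this to nonnegative Ricci curvature \cite{Ros06}, and later constructed an embedded example of genus three and index one in a positively curved $\mathbb{RP}^3$ \cite{Ros25}.

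For arbitrary index, Schoen, Marques and Neves conjectured that positive Ricci curvature forces a linear bound on the first Betti number \cite{Mar14,Nev14}. Harmonic one-forms give such bounds in special ambient spaces \cite{Ros06,Sav10,ACS18}, and Song's covering method gives them under an area bound \cite{Son23}. Caniato \cite{Can26} recently settled the case of orientable two-sided surfaces by proving $\gamma(\Sigma)\le8\Ind(\Sigma)$. He asked for the least constant $C_*$ that can replace $8$ in all closed three-manifolds of positive Ricci curvature. By Ros's example, $C_*\ge3$.

\subsection{Main results}

Our first theorem determines this constant.

\begin{theorem}[The optimal genus--index inequality]\label{thm:genus}
Let $\iota:\Sigma\to(M^3,\bar g)$ be a closed connected orientable two-sided minimal immersion, and suppose that $\Ric_M\ge0$ along $\iota$. Then
\begin{equation}\label{eq:genus}
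\gamma(\Sigma)\le3\Ind(\Sigma),
\end{equation}
unless $\Sigma$ is a stable, totally geodesic, flat torus. The exception does not occur if $\Ric_M>0$. In particular, $C_*=3$.
\end{theorem}

For example, let $M$ be closed and orientable, with a bumpy metric of positive Ricci curvature. Its $p$-width is realized by a connected two-sided embedded minimal surface of index $p$ \cite{Zho20,MN21}. By Theorem~\ref{thm:genus}, that surface has genus at most $3p$.

The same method gives an inequality that needs no hypothesis on the ambient manifold.

\begin{theorem}[Arbitrary ambient curvature]\label{thm:scalar}
Every closed connected orientable two-sided minimal immersion $\iota:\Sigma\to(M^3,\bar g)$ satisfies
\begin{equation}\label{eq:scalar}
\int_\Sigma\bigl(R_M+|A_\Sigma|^2\bigr)\,\omega_\Sigma\le24\pi\Ind(\Sigma)+8\pi,
\end{equation}
and the term $8\pi$ can be omitted if $\gamma(\Sigma)+\Ind(\Sigma)$ is odd. If $\Ric_M\ge-2\kappa\bar g$ along $\iota$, for some $\kappa\ge0$, then
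\begin{equation}\label{eq:additive}
\gamma(\Sigma)\le3\Ind(\Sigma)+2+\frac{\kappa}{\pi}\Area(\Sigma).
\end{equation}
\end{theorem}

At index one, \eqref{eq:scalar} is the estimate used by Marques and Neves in \cite{MN12}. A slice of $\Sph^2\times\Sph^1$ gives equality in \eqref{eq:scalar}, and the equator of $\Sph^3$ gives equality in its odd version. If $R_M\ge6$, then $\Area(\Sigma)\le4\pi\Ind(\Sigma)+4\pi/3$. The corresponding bounds in \cite{Can26} have constants that depend on $\bar g$.

\subsection{The spectral inequality and the balancing theorem}

Let $(\Sigma,h)$ be a closed connected oriented Riemannian surface of genus $\gamma$, with Laplace eigenvalues $0=\lambda_0<\lambda_1\le\lambda_2\le\cdots$. Yang and Yau proved that $\lambda_1\Area$ is at most $8\pi$ times the degree of any nonconstant meromorphic function. El Soufi and Ilias \cite{ESI84} combined this with Brill--Noether theory to get
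\begin{equation}\label{eq:YY}
\lambda_1\Area(\Sigma)\le8\pi\fl{\frac{\gamma+3}{2}}.
\end{equation}
This is sharp in genus zero and two \cite{Her70,NS19}. Improvements in other genera appear in \cite{Kar19,Ros22,KV22}.

Yau asked for a counterpart for $\lambda_k$ \cite{Yau82}. Korevaar \cite{Kor93} obtained a bound $C(\gamma+1)k$, and Hassannezhad \cite{Has11} obtained $C(\gamma+k)$. Signed potentials were treated in \cite{GNS16}. These proofs use disjointly supported test functions, and their constants are far from those of \eqref{eq:YY}. The sharp bounds for all $k$ are known on the sphere \cite{KNPP21} and on the projective plane \cite{Kar21}, through the classification of harmonic two-spheres.

The closest earlier result in general genus is again Caniato's. For $V\in C^\infty(\Sigma,\R)$, let $I_V$ be the index of
\[
Q_V(f):=\int_\Sigma\bigl(|\nabla f|^2-Vf^2\bigr)\,\omega_\Sigma .
\]
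He proved that $\int V\le4\pi(\gamma+N-1)+(I_V/N)\int\max\{V,0\}$ for every integer $N\ge2$ \cite[Theorem 1.4]{Can26}. His test maps take values in $\mathbb{CP}^{N-1}$, and the last term pays for their failure to be orthogonal to the negative eigenfunctions. Our test maps are exactly orthogonal, and no such term appears.

\begin{theorem}[The scalar spectral inequality]\label{thm:spectral}
For every $V\in C^\infty(\Sigma,\R)$, of any sign,
\begin{equation}\label{eq:spectral}
\int_\Sigma V\,\omega_\Sigma\le8\pi\fl{\frac{3I_V+\gamma}{2}}.
\end{equation}
The inequality is strict if $I_V\ge2$.
\end{theorem}

\begin{corollary}[Yang--Yau for all eigenvalues]\label{cor:YY}
For every $k\ge1$,
\begin{equation}\label{eq:YYk}
\lambda_k\Area(\Sigma)\le8\pi\fl{\frac{3k+\gamma}{2}}.
\end{equation}
\end{corollary}

For $k=1$ this is \eqref{eq:YY}. Little is lost when $k=\gamma$. Indeed, joining $k$ equilateral flat tori by thin necks makes $\lambda_k\Area$ arbitrarily close to $8\pi^2k/\sqrt3\approx14.5\pi k$, while \eqref{eq:YYk} gives $16\pi k$. When $k$ is much larger than $\gamma$, a separate localization argument based on \cite{KNPP21} gives the exact leading term.

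\begin{theorem}[Asymptotics of extremal eigenvalues]\label{thm:asymptotic}
There is a universal constant $C$ such that, for all $k\ge\max\{\gamma,1\}$,
\[
\lambda_k\Area(\Sigma)\le8\pi k+C\gamma^{1/5}k^{4/5}.
\]
Hence the supremum of $\lambda_k\Area(\Sigma)$, over all metrics or over any conformal class, is asymptotic to $8\pi k$ as $k\to\infty$.
\end{theorem}

Theorem~\ref{thm:spectral} follows from an existence theorem for meromorphic functions, which is the central result of the paper. We identify $\C\cup\{\infty\}$ with the unit sphere $\Sph^2\subset\R^3$.

\begin{theorem}[Simultaneous balancing]\label{thm:balance}
Let $\Sigma$ be a closed connected Riemann surface of genus $\gamma$, and let $\mu_1,\dots,\mu_k$, with $k\ge1$, be finite signed Borel measures on $\Sigma$ without atoms. There is a holomorphic map $u:\Sigma\to\Sph^2$ such that
\[
\deg u\le\fl{\frac{3k+\gamma}{2}}
\qquad\text{and}\qquad
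\int_\Sigma u\,d\mu_j=0\in\R^3\quad\text{for }j=1,\dots,k.
\]
Whenever $k\le\gamma+1$, there exist $\Sigma$ and $\mu_1,\dots,\mu_k$ for which no map of smaller degree has this property.
\end{theorem}

For one positive measure, this recovers both Hersch's balancing and the Brill--Noether bound for the gonality. Neither is used in the existence proof. The theorem is a holomorphic analogue of the Hobby--Rice theorem \cite{HR65}, which balances $k$ nonatomic measures on an interval by a $\pm1$-valued function with at most $k$ jumps. Like Pinkus's proof of that theorem \cite{Pin76}, ours ends with a Borsuk--Ulam argument.

The proof runs as follows. We consider the set $\cX_d$ of all holomorphic maps of degree \emph{at most} $d$, with the $L^2$ topology. In this topology bubbles disappear, so $\cX_d$ is compact and maps of different degrees are attached to one another. By Abel's theorem, the based maps of degree exactly $d$ are cut out by $\gamma$ holomorphic equations in a Stein manifold of dimension $2d$. The Andreotti--Frankel theorem then shows that raising the degree does not change the cohomology of $\cX_d$ in low dimensions. On the other hand, $\cX_d$ can be contracted inside $\cX_{d'}$ for large $d'$. Together these facts give
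\[
\widetilde H^i(\cX_d;\Z_2)=0\qquad\text{for }i\le2d-\gamma .
\]
The $3k$ integrals in the theorem form a map $\cX_d\to\R^{3k}$ that commutes with the rotations by $\pi$ about the coordinate axes. Such a map has a zero as soon as $2d-\gamma\ge3k-1$.

The study of spaces of meromorphic functions through pairs of divisors goes back to Segal \cite{Seg79}; see also \cite{CCMM91}. The use of Lefschetz-type vanishing to produce special divisors is in the spirit of Fulton--Lazarsfeld \cite{FL81}. The passage from \eqref{eq:spectral} to minimal surfaces uses the same Gauss equations as \cite{Can26}.

\subsection{Related questions}

Three questions remain open here. First, \eqref{eq:YYk} is not sharp for large $k$ in fixed genus, and Theorem~\ref{thm:asymptotic} does not give a bounded error. Does $\lambda_k\Area\le8\pi(k+\gamma)$ always hold? This is the theorem of \cite{KNPP21} for $\gamma=0$, and it follows from \eqref{eq:YYk} for $k\le\gamma+1$. Second, we know equality in \eqref{eq:genus} only at index at most one, and we do not determine the best ratio $\gamma/\Ind$ for large index. Third, our argument is two-dimensional. It does not address the question on higher-dimensional hypersurfaces raised in \cite{Can26}.

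Section~\ref{sec:test} proves Theorem~\ref{thm:balance}, Theorem~\ref{thm:spectral} and Corollary~\ref{cor:YY}. Section~\ref{sec:minimal} applies them to minimal surfaces. Section~\ref{sec:local} proves Theorem~\ref{thm:asymptotic}.

\section{Meromorphic test functions and the spectral estimate}\label{sec:test}

Fix a closed connected Riemann surface $\Sigma$ of genus $\gamma$, with a conformal metric. For $d\ge0$, let $\cH_d$ be the set of holomorphic maps $\Sigma\to\Sph^2$ of degree $d$. Thus $\cH_0$ consists of the constants, including $\infty$. Set
\[
\cX_d:=\cH_0\cup\dots\cup\cH_d\subset L^2(\Sigma,\R^3),
\]
with the induced topology.

We write $H^*$ and $H_c^*$ for sheaf (\v Cech) cohomology with coefficients in $\Z_2$, without and with compact supports. All spaces below are locally compact and metrizable. For a closed subset $Z\subset Y$ there is an exact sequence
\begin{equation}\label{eq:les}
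\cdots\to H_c^i(Y\setminus Z)\to H_c^i(Y)\to H_c^i(Z)\to H_c^{i+1}(Y\setminus Z)\to\cdots .
\end{equation}
We also use homotopy invariance, Poincar\'e duality, the isomorphism $H_c^i(Y\times\R^2)\cong H_c^{i-2}(Y)$, and the Leray spectral sequence; see \cite{Bre97}.

\begin{lemma}[Compactness]\label{lem:compact}
Every sequence in $\cX_d$ has a subsequence that converges to some $u\in\cX_d$, locally uniformly outside a finite set. If $\deg u=d$, the convergence is uniform on $\Sigma$. Consequently:
\begin{enumerate}
\item $\cX_d$ is compact, and on $\cH_d$ the $L^2$ topology is that of uniform convergence;
\item $u\mapsto\int u\,d\mu$ is continuous on $\cX_d$ for every finite signed Borel measure $\mu$ without atoms.
\end{enumerate}
\end{lemma}

\begin{proof}
Sequences of constants need no argument, so we may assume that the maps $u_n$ have a common degree $e$ with $1\le e\le d$. After passing to a subsequence, their fibers over $0$, $1$ and $\infty$ converge to subsets of a finite set $S$. By Montel's theorem, a further subsequence converges locally uniformly on $\Sigma\setminus S$ to a holomorphic map $u$. If $u$ is not constant, Hurwitz's theorem shows that it takes each value at most $e$ times. By Picard's theorem it extends across $S$, and $\deg u\le e$.

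Suppose that $\deg u=d$. Choose disjoint closed disks about the points of $S$, so small that some regular value $a\in\C$ of $u$ is not attained on them. For large $n$, the map $u_n$ takes the value $a$ at $d$ points outside the disks, and hence nowhere on them. The functions $1/(u_n-a)$ are then holomorphic on the disks and converge uniformly on their boundaries. By the maximum principle they converge uniformly on the disks.

Statements (1) and (2) follow by dominated convergence, applied along subsequences of an arbitrary subsequence.
\end{proof}

The Andreotti--Frankel theorem \cite{AF59} states that a Stein manifold of complex dimension $m$ has no homology in degrees greater than $m$. We need the following standard consequence, which requires no transversality.

\begin{lemma}[Zero sets in Stein manifolds]\label{lem:stein}
Let $Y$ be a Stein manifold of pure complex dimension $m$, and let $Z$ be the common zero set of $r$ holomorphic functions on $Y$. Then $H_c^i(Z)=0$ for $i<m-r$.
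\end{lemma}

\begin{proof}
We use induction on $r$, for all $Y$ at once. If $r=0$, then $H_c^i(Y)\cong H_{2m-i}(Y;\Z_2)=0$ for $i<m$.

For $r\ge1$, call the functions $f_1,\dots,f_r$ and put $Z':=\{f_1=\dots=f_{r-1}=0\}$. The set $Z'\setminus Z$ is cut out by $r-1$ functions in the Stein manifold $\{f_r\ne0\}$. If $i<m-r$, both outer terms of the exact sequence
\[
H_c^i(Z')\to H_c^i(Z)\to H_c^{i+1}(Z'\setminus Z)
\]
vanish by the induction hypothesis.
\end{proof}

\begin{proposition}[Maps of fixed degree]\label{prop:fixed}
For $d\ge1$, we have $H_c^i(\cH_d)=0$ for all $i<2d-\gamma$.
\end{proposition}

\begin{proof}
Fix $x_0\in\Sigma$, and set $\Sigma^*:=\Sigma\setminus\{x_0\}$ and $\cH_d^1:=\{u\in\cH_d:u(x_0)=1\}$.

\medskip\noindent\textbf{Step 1: reduction to based maps.}
The closed subset $\{u(x_0)=\infty\}$ of $\cH_d$ is homeomorphic to $\cH_d^1$, by composition with a M\"obius transformation. Its complement is homeomorphic to $\cH_d^1\times\C$, through $u\mapsto(u-u(x_0)+1,\,u(x_0))$. By \eqref{eq:les}, it is enough to prove the vanishing for $\cH_d^1$.

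\medskip\noindent\textbf{Step 2: a Stein manifold of pairs of divisors.}
Since $\Sigma^*$ is a smooth affine curve, $\Sym^d(\Sigma^*)$ is a smooth affine variety of dimension $d$. Let
\[
W\subset\Sym^d(\Sigma^*)\times\Sym^d(\Sigma^*)
\]
be the set of pairs $(D,D')$ with disjoint supports. It is the complement of a hypersurface in a Stein manifold, so it is a Stein manifold of dimension $2d$.

Let $\alpha:W\to\operatorname{Jac}(\Sigma)$ be the holomorphic map that sends $(D,D')$ to the class of $D-D'$. Choose a coordinate ball $B\subset\operatorname{Jac}(\Sigma)$ centered at $0$. The open set $Y:=\alpha^{-1}(B)$ is Stein, because the graph of $\alpha$ identifies it with a closed submanifold of $W\times B$. The set $Z:=\alpha^{-1}(0)$ is the common zero set in $Y$ of the $\gamma$ components of $\alpha$. Lemma~\ref{lem:stein} gives $H_c^i(Z)=0$ for $i<2d-\gamma$.

\medskip\noindent\textbf{Step 3: identification of $Z$ with $\cH_d^1$.}
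Assign to $u\in\cH_d^1$ its divisors of zeros and of poles. By Abel's theorem this is a bijection onto $Z$, and by Hurwitz's theorem it is continuous.

To check the continuity of the inverse, let $(D_n,D_n')\to(D,D')$ in $Z$, and let $u_n$ and $u$ be the corresponding maps. Let $G(x,p)$ be the Green function of $\Sigma$, normalized to behave like $\log\operatorname{dist}(x,p)$. Then
\[
\log|u_n(x)|=\sum_{p\in D_n}\bigl(G(x,p)-G(x_0,p)\bigr)-\sum_{q\in D_n'}\bigl(G(x,q)-G(x_0,q)\bigr),
\]
where $|\cdot|$ is the modulus on $\C$. Hence $|u_n|\to|u|$ outside a finite set. Any subsequential limit of $(u_n)$ in $\cX_d$ is therefore of the form $e^{i\theta}u$. It has degree $d$, so the convergence is uniform by Lemma~\ref{lem:compact}. Evaluation at $x_0$ gives $e^{i\theta}=1$.
\end{proof}

\begin{lemma}[Contraction in higher degree]\label{lem:contract}
For every $d\ge0$ there is $d'>d$ such that the inclusion $\cX_d\to\cX_{d'}$ is homotopic to a constant map.
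\end{lemma}

\begin{proof}
Choose a meromorphic function $f$ of degree $e>d$, and let $d':=d+e$. We concatenate the homotopies
\[
(u,t)\mapsto u-tf,\qquad\qquad (u,t)\mapsto\frac{u-f}{1-t},\qquad\qquad t\in[0,1].
\]
Both are defined to be the constant $\infty$ when $u\equiv\infty$, and the second is defined to be the constant $\infty$ when $t=1$. They take values in $\cX_{d'}$.

To prove continuity, let $(u_n,t_n)\to(u,t)$. By Lemma~\ref{lem:compact}, we may assume that $u_n\to u$ pointwise outside a finite set. For $c\in\C$, the map $(w,t)\mapsto w-tc$ is continuous on $\Sph^2\times[0,1]$. So the first homotopy converges pointwise outside a finite set, and hence in $L^2$.

The map $(w,t)\mapsto w/(1-t)$, with value $\infty$ at $t=1$, is continuous on $(\Sph^2\setminus\{0\})\times[0,1]$. Since $\deg u<\deg f$, the function $u-f$ has only finitely many zeros. The same argument therefore applies to the second homotopy.
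\end{proof}

\begin{proposition}[Acyclicity]\label{prop:acyclic}
For $d\ge0$, we have $\widetilde H^i(\cX_d)=0$ for all $i\le2d-\gamma$.
\end{proposition}

\begin{proof}
Fix $i\le2d-\gamma$ and $e\ge d$. The compact set $\cX_e$ has complement $\cH_{e+1}$ in the compact set $\cX_{e+1}$. Thus \eqref{eq:les} gives an exact sequence
\[
H^i(\cX_{e+1})\to H^i(\cX_e)\to H_c^{i+1}(\cH_{e+1}).
\]
Since $i+1<2(e+1)-\gamma$, the last group vanishes by Proposition~\ref{prop:fixed}. It follows that the restriction $H^i(\cX_{d'})\to H^i(\cX_d)$ is surjective for every $d'>d$. For the $d'$ of Lemma~\ref{lem:contract}, this restriction factors through the cohomology of a point.
\end{proof}

The antipodal map of $\Sph^2$ is not holomorphic, so the classical Borsuk--Ulam theorem does not apply to $\cX_d$. We use instead the group $\Gamma\cong\Z_2\times\Z_2$ of diagonal matrices in $SO(3)$. The next lemma is a standard instance of the cohomological index method \cite{FH88}. The action need not be free.

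\begin{lemma}[Zeros of equivariant maps]\label{lem:BU}
Let $X$ be a nonempty compact metrizable $\Gamma$-space with $\widetilde H^i(X)=0$ for $i\le3k-1$. Then every continuous equivariant map $F:X\to(\R^3)^k$ has a zero.
\end{lemma}

\begin{proof}
Take $N=3k$, and let $\Gamma$ act on $E:=\Sph^N\times\Sph^N$ by the two antipodal maps. The quotient $B=\mathbb{RP}^N\times\mathbb{RP}^N$ has
\[
H^*(B)=\Z_2[a,b]/(a^{N+1},b^{N+1}).
\]
The representation $\R^3$ is the sum of the three nontrivial characters of $\Gamma$. Hence the vector bundle $\mathcal V:=E\times_\Gamma(\R^3)^k$ over $B$ has top Stiefel--Whitney class
\[
w_{3k}(\mathcal V)=\bigl(ab(a+b)\bigr)^k\ne0 .
\]

Consider the Leray spectral sequence of the fiber bundle $\pi:E\times_\Gamma X\to B$. Its bottom row is $H^*(B)$, and its rows $1,\dots,3k-1$ vanish. A differential into position $(3k,0)$ must start at $(3k-r,r-1)$ with $2\le r\le3k$, and so it is zero. Thus $\pi^*$ is injective in degree $3k$, and $\pi^*w_{3k}(\mathcal V)\neq0$.

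If $F$ had no zero, then $F/|F|$ would lift $\pi$ to the unit sphere bundle of $\mathcal V$. The class $w_{3k}(\mathcal V)$ pulls back to zero on that sphere bundle. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:balance}]
\textbf{Existence.} Let $d:=\lfloor(3k+\gamma)/2\rfloor$, so that $2d-\gamma\ge3k-1$. Rotations of $\Sph^2$ are holomorphic, so $\Gamma$ acts on $\cX_d$ by composition. The map
\[
F:\cX_d\to(\R^3)^k,\qquad F(u):=\Bigl(\int_\Sigma u\,d\mu_1,\dots,\int_\Sigma u\,d\mu_k\Bigr),
\]
is equivariant, and it is continuous by Lemma~\ref{lem:compact}. By Proposition~\ref{prop:acyclic} and Lemma~\ref{lem:BU}, it has a zero.

\medskip\noindent\textbf{Optimality.} Suppose that $k\le\gamma+1$. Let $\Sigma_1,\dots,\Sigma_{k-1}$ be tori, and let $\Sigma_k$ be a general curve of genus $\gamma-k+1$. A nonconstant meromorphic function has degree at least $2$ on a torus. On $\Sigma_k$ it has degree at least $\lfloor(\gamma-k+4)/2\rfloor$, by the Brill--Noether theorem \cite[Chapter V]{ACGH85}.

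Join these surfaces in a chain by the plumbing $zw=t$ at $k-1$ pairs of points. The resulting surface $\Sigma(t)$ has genus $\gamma$. It contains disjoint conformal copies of the $\Sigma_j$, with disks of radius $\sqrt t$ about the chosen points removed. Let $\mu_j$ be a fixed smooth probability measure on $\Sigma_j$, supported away from those points.

Suppose that, along a sequence $t\to0$, there are holomorphic maps $u_t:\Sigma(t)\to\Sph^2$ of degree at most $d$ that balance every $\mu_j$. As in Lemma~\ref{lem:compact}, a subsequence converges on each $\Sigma_j$, locally uniformly outside a finite set, to a holomorphic map $v_j$. Counting the preimages of a generic value gives $\sum_j\deg v_j\le d$. Since $\int v_j\,d\mu_j=0$, no $v_j$ is constant. Therefore
\[
d\ge2(k-1)+\fl{\frac{\gamma-k+4}{2}}=\fl{\frac{3k+\gamma}{2}}.
\]
So $\Sigma(t)$ is the required example for all small $t$.
\end{proof}

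We turn to the spectral estimate. Given $V\in C^\infty(\Sigma,\R)$, let $E_-$ be the span of the eigenfunctions of $-\Delta-V$ with negative eigenvalues, so that $\dim E_-=I_V$. By the spectral theorem,
\begin{equation}\label{eq:perp}
f\perp E_-\quad\Longrightarrow\quad Q_V(f)\ge0,\text{ with equality only if }-\Delta f=Vf .
\end{equation}
For $\xi:\Sigma\to\R^3$, we write $Q_V(\xi)$ for the sum over the three components. We write $\xi\perp E_-$ if each component is orthogonal to $E_-$. A holomorphic map $u:\Sigma\to\Sph^2$ satisfies $|u|=1$ and $\int|\nabla u|^2=8\pi\deg u$, so
\begin{equation}\label{eq:Qu}
Q_V(u)=8\pi\deg u-\int_\Sigma V\,\omega_\Sigma .
\end{equation}

The next proposition restricts the equality case of \eqref{eq:spectral}. Its proof adapts arguments of Ros \cite{Ros06} and Karpukhin \cite{Kar19}.

\begin{proposition}[The equality case]\label{prop:equality}
Suppose that $I:=I_V\ge1$ and $\int V\,\omega_\Sigma=8\pi d$, where $d=\lfloor(3I+\gamma)/2\rfloor$. Then $I=1$, and $\gamma$ is even and different from $4$.
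\end{proposition}

\begin{proof}
\textbf{Step 1: the potential.}
Apply Theorem~\ref{thm:balance} to the measures $\phi\,\omega_\Sigma$, with $\phi$ ranging over a basis of $E_-$. This gives $u\in\cX_d$ with $u\perp E_-$. For every such $u$, \eqref{eq:perp} and \eqref{eq:Qu} force $\deg u=d$ and $-\Delta u=Vu$. Taking the scalar product with $u$, we find $V=|\nabla u|^2$.

\medskip\noindent\textbf{Step 2: holomorphic variations.}
Let $\xi$ be a holomorphic section of $u^*T\Sph^2$, regarded as an $\R^3$-valued function with $\langle\xi,u\rangle=0$. The maps $u_t:=(u+t\xi)/|u+t\xi|$ satisfy $\bar\partial u_t=O(t^2)$. The energy of a map to $\Sph^2$ exceeds $8\pi$ times its degree by a fixed multiple of the squared $L^2$ norm of its $\bar\partial$-derivative. Hence $\int|\nabla u_t|^2=8\pi d+O(t^4)$.

On the other hand, $u_t=u+t\xi-\tfrac12t^2|\xi|^2u+O(t^3)$. So the coefficient of $t^2$ in the energy is $\int(|\nabla\xi|^2-|\nabla u|^2|\xi|^2)=Q_V(\xi)$. Thus $Q_V(\xi)=0$.

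Suppose in addition that $\xi\perp E_-$, which amounts to $3I$ real linear conditions. Then $-\Delta\xi=V\xi$ by \eqref{eq:perp}, and
\[
0=\Delta\langle\xi,u\rangle=2\langle\nabla\xi,\nabla u\rangle .
\]
On a disk where $u$ is a biholomorphism onto its image, write $\xi=X\circ u$ with $X$ a holomorphic vector field. The last identity reads $|\nabla u|^2\,(\operatorname{div}X)\circ u=0$. A conformal vector field without divergence is Killing. Hence $\xi=a\times u$ on the disk for some $a\in\R^3$, and then on all of $\Sigma$, since both sides are holomorphic sections.

The $3I$ conditions therefore cut out a space of real dimension at most three, and
\[
2h^0(u^*T\Sph^2)\le3I+3 .
\]
By Riemann--Roch, $h^0(u^*T\Sph^2)\ge2d+1-\gamma\ge3I$. We conclude that $I=1$, $h^0(u^*T\Sph^2)=3$ and $2d=\gamma+2$. In particular $\gamma$ is even.

\medskip\noindent\textbf{Step 3: genus four.}
Suppose that $\gamma=4$, so that $d=3$. Let $L:=u^*\mathcal O(1)$, and let $\mathcal K$ be the canonical bundle. Since $h^0(L^2)=3$ and $h^0(\mathcal K)=4$, the bundle $L':=\mathcal K\otimes L^{-1}$ is not isomorphic to $L$. It has degree three, and $h^0(L')=h^0(L)\ge2$ by Riemann--Roch. The ratio of two independent sections of $L'$ is a nonconstant map $u'\in\cX_3$.

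The space $E_-$ is spanned by a positive function. By Hersch's lemma \cite{Her70}, any nonatomic finite positive measure on $\Sph^2$ has center of mass zero after a suitable M\"obius transformation. So we may assume that $u'\perp E_-$. Step 1 gives $\deg u'=3$, whence $u'^*\mathcal O(1)\cong L'$. It also gives $|\nabla u'|^2=V=|\nabla u|^2$.

Thus $u'\circ u^{-1}$ is locally an orientation-preserving isometry of $\Sph^2$. By analytic continuation, $u'$ is the composition of $u$ with a rotation. This implies $L'\cong L$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spectral}]
If $I_V=0$, then $\int V\,\omega_\Sigma=-Q_V(1)\le0$. Otherwise, apply Theorem~\ref{thm:balance} to the measures $\phi\,\omega_\Sigma$, with $\phi$ ranging over a basis of $E_-$. We obtain a holomorphic map $u\perp E_-$ of degree at most $\lfloor(3I_V+\gamma)/2\rfloor$. Now \eqref{eq:perp} and \eqref{eq:Qu} give \eqref{eq:spectral}. Strictness for $I_V\ge2$ is contained in Proposition~\ref{prop:equality}.
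\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:YY}]
The constant potential $V=\lambda_k$ has $I_V\le k$.
\end{proof}

\begin{remark}[Surfaces with boundary]
Let $\Omega$ be a compact connected oriented Riemannian surface of genus $\gamma$ with smooth boundary. It embeds conformally in a closed surface of the same genus. Apply Theorem~\ref{thm:balance} to the measures $\phi_j\,ds$ on $\partial\Omega$, where $\phi_0,\dots,\phi_{k-1}$ are the first $k$ Steklov eigenfunctions. This gives
\[
\sigma_k\operatorname{Length}(\partial\Omega)\le8\pi\fl{\frac{3k+\gamma}{2}},
\]
whatever the number of boundary components. The same argument proves \eqref{eq:YYk} for Neumann eigenvalues.
\end{remark}

\section{Curvature potentials and the optimal genus bound}\label{sec:minimal}

In this section $\iota:\Sigma\to(M^3,\bar g)$ is a closed connected orientable two-sided minimal immersion. We write $\gamma:=\gamma(\Sigma)$, $I:=\Ind(\Sigma)$ and $V_\Sigma:=|A_\Sigma|^2+\Ric_M(\nu,\nu)$, so that $I_{V_\Sigma}=I$. For an orthonormal tangent frame $e_1,e_2$, set
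\[
b_\Sigma:=\Ric_M(e_1,e_1)+\Ric_M(e_2,e_2).
\]

\begin{lemma}[The integral of the Jacobi potential]\label{lem:gauss}
We have
\begin{equation}\label{eq:gauss}
\int_\Sigma V_\Sigma\,\omega_\Sigma
=8\pi(\gamma-1)+\int_\Sigma b_\Sigma\,\omega_\Sigma
=4\pi(\gamma-1)+\frac12\int_\Sigma\bigl(R_M+|A_\Sigma|^2\bigr)\,\omega_\Sigma .
\end{equation}
\end{lemma}

\begin{proof}
Let $\sigma$ be the ambient sectional curvature of $T\Sigma$, and let $K_\Sigma$ be the Gauss curvature. In dimension three,
\[
b_\Sigma=2\sigma+\Ric_M(\nu,\nu),\qquad R_M=2\sigma+2\Ric_M(\nu,\nu).
\]
The Gauss equation for a minimal surface is $K_\Sigma=\sigma-\frac12|A_\Sigma|^2$. Hence
\begin{equation}\label{eq:pointwise}
V_\Sigma=-2K_\Sigma+b_\Sigma=-K_\Sigma+\tfrac12\bigl(R_M+|A_\Sigma|^2\bigr).
\end{equation}
Integrate and apply the Gauss--Bonnet theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:genus}]
The hypothesis gives $V_\Sigma\ge0$ and $b_\Sigma\ge0$.

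Suppose first that $I=0$. Testing with the constant function gives $\int V_\Sigma\le0$, so $V_\Sigma\equiv0$. Thus $\Sigma$ is totally geodesic and $\Ric_M(\nu,\nu)\equiv0$, which is impossible if $\Ric_M>0$. By \eqref{eq:gauss}, either $\gamma=0$, or $\gamma=1$ and $b_\Sigma\equiv0$. In the second case $K_\Sigma\equiv0$ by \eqref{eq:pointwise}.

Now let $I\ge1$, and suppose for a contradiction that $\gamma\ge3I+1$. Theorem~\ref{thm:spectral} and \eqref{eq:gauss} yield
\[
8\pi(\gamma-1)\le\int_\Sigma V_\Sigma\,\omega_\Sigma
\le8\pi\fl{\frac{3I+\gamma}{2}}
\le8\pi\fl{\frac{2\gamma-1}{2}}=8\pi(\gamma-1).
\]
Equality holds throughout. By Proposition~\ref{prop:equality}, $I=1$, and $\gamma$ is even and different from $4$. But the equality $\lfloor(3+\gamma)/2\rfloor=\gamma-1$ forces $\gamma\in\{4,5\}$. This contradiction proves \eqref{eq:genus}.

Hence $C_*\le3$. The surface of genus three and index one in \cite{Ros25} shows that $C_*\ge3$.
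\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:scalar}]
Let $\epsilon\in\{0,1\}$ be the residue of $\gamma+I$ modulo two. Theorem~\ref{thm:spectral} states that
\[
\int_\Sigma V_\Sigma\,\omega_\Sigma\le12\pi I+4\pi\gamma-4\pi\epsilon .
\]
When we insert the second expression in \eqref{eq:gauss}, the genus cancels and we obtain
\[
\int_\Sigma\bigl(R_M+|A_\Sigma|^2\bigr)\,\omega_\Sigma\le24\pi I+8\pi(1-\epsilon).
\]
If $\Ric_M\ge-2\kappa\bar g$, then $b_\Sigma\ge-4\kappa$. The first expression in \eqref{eq:gauss} then gives
\[
8\pi(\gamma-1)-4\kappa\Area(\Sigma)\le12\pi I+4\pi\gamma,
\]
which is \eqref{eq:additive}.
\end{proof}

\begin{remark}[Constant mean curvature]
If $\iota$ has constant mean curvature $H=\operatorname{tr}A_\Sigma$, the first identity in \eqref{eq:pointwise} becomes $V_\Sigma=H^2-2K_\Sigma+b_\Sigma$. So when $\Ric_M\ge0$ and $H\neq0$, the same proof gives $\gamma\le3I_{V_\Sigma}$. Here $I_{V_\Sigma}$ exceeds the index under the volume constraint by at most one.
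\end{remark}

\section{Localization and the asymptotics of extremal eigenvalues}\label{sec:local}

This section is independent of the previous two. We use the theorem of Karpukhin, Nadirashvili, Penskoi and Polterovich \cite{KNPP21}: every smooth metric on $\Sph^2$ satisfies $\lambda_k\Area\le8\pi k$ for all $k\ge1$. We transfer it to higher genus by cutting the surface into planar pieces along circles that carry little of the potential. The letter $C$ denotes universal constants.

\begin{lemma}[Test functions on the sphere]\label{lem:sphere}
Let $W\ge0$ be a bounded measurable function on the round sphere, with $\int W>0$. There is a subspace $F\subset W^{1,2}(\Sph^2)$ of finite dimension at least $\frac1{8\pi}\int W$ such that every nonzero $f\in F$ satisfies
\[
\int|\nabla f|^2\le\int Wf^2\qquad\text{and}\qquad\int Wf^2>0 .
\]
\end{lemma}

\begin{proof}
Choose smooth positive functions $W_n\to W$ in $L^2$ with $\int W_n=\int W$. Let $I_n\ge1$ be the number of negative eigenvalues of $-\Delta-W_n$. The metric $W_ng_{\Sph^2}$ has area $\int W$ and satisfies $\lambda_{I_n}\ge1$. By \cite{KNPP21}, it follows that $I_n\ge m:=\lceil\frac1{8\pi}\int W\rceil$.

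Since $W^{1,2}\subset L^4$, the eigenvalues of $-\Delta-W_n$ converge to those of $-\Delta-W$. So the first $m$ eigenvalues of $-\Delta-W$ are nonpositive. Let $F$ be spanned by corresponding eigenfunctions. If $f\in F$ has $\int Wf^2=0$, then $f$ is constant, and hence zero.
\end{proof}

\begin{proposition}[The localized estimate]\label{prop:local}
There is a universal $\delta_0>0$ with the following property. If $\Sigma$ is a closed connected oriented Riemannian surface of genus $\gamma\ge1$, if $V\ge0$ is smooth, and if $0<\delta\le\delta_0$, then
\[
\int_\Sigma V\,\omega_\Sigma\le8\pi(1+C\delta)I_V+C\gamma\delta^{-4}.
\]
\end{proposition}

\begin{proof}
Set $\mu:=V\omega_\Sigma$ and fix $x_0\in\Sigma$. Distances, balls and gradients will refer to the complete conformal hyperbolic metric on $\Sigma\setminus\{x_0\}$, whose area is less than $4\pi\gamma$. This does not affect Dirichlet integrals.

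Fix $r>0$ with $10r<\operatorname{arcsinh}1$. By the collar theorem \cite[Chapter 4]{Bus92}, the set where the injectivity radius is less than $10r$ lies in a disjoint union of open annuli, namely collars and the cusp. Let $T$ be the compact set where the injectivity radius is at least $10r$. We take $\delta_0\le r/10$.

\medskip\noindent\textbf{Step 1: cutting into planar pieces.}
Let $\{p_i\}$ be a maximal $r$-separated subset of $T$. It has at most $C\gamma$ points, the balls $B(p_i,r)$ cover $T$, and no point lies in more than $C$ of the balls $B(p_i,3r)$. By averaging over $[r,2r]$, we can choose radii $\rho_i\in[r,2r]$ such that
\[
\mu\bigl(\{|\operatorname{dist}(\cdot,p_i)-\rho_i|<2\delta\}\bigr)\le\frac{4\delta}{r}\,\mu\bigl(B(p_i,3r)\bigr).
\]
Let $Z$ be the union of the circles $\partial B(p_i,\rho_i)$. Define
\[
\chi:=\min\Bigl\{1,\ \max\bigl\{0,\ \delta^{-1}\operatorname{dist}(\cdot,Z)-1\bigr\}\Bigr\},\qquad\chi(x_0):=1 .
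\]
Then $\chi$ is Lipschitz on $\Sigma$, it vanishes near $Z$, and
\begin{equation}\label{eq:mass}
\mu(\{\chi<1\})\le C\delta\,\mu(\Sigma).
\end{equation}

A component $\Omega$ of $\Sigma\setminus Z$ either lies in one of the disks $B(p_i,\rho_i)$ or is disjoint from $T$. In the second case it lies in a collar, or in the cusp with $x_0$ added. In all cases, $\Omega$ embeds conformally in $\Sph^2$.

\medskip\noindent\textbf{Step 2: controlling the cutoff.}
The gradient of $\chi$ is supported in $Y:=\{\delta\le\operatorname{dist}(\cdot,Z)\le2\delta\}$, where the injectivity radius is at least $7r$. Choose a maximal $\delta^2$-separated subset of $Y$, and let $B_l$ be the balls of radius $\delta^2$ about its points. These balls cover $Y$, avoid $Z$, and have universally bounded overlap. There are at most $C\gamma\delta^{-4}$ of them.

Suppose that $f\in W^{1,2}_{\mathrm{loc}}(\Sigma\setminus Z)$ has mean zero on every $B_l$. The Poincar\'e inequality on these balls gives
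\[
\int|\nabla\chi|^2f^2\le\delta^{-2}\sum_l\int_{B_l}f^2\le C\delta^2\int_{\Sigma\setminus Z}|\nabla f|^2 .
\]
Therefore, for a universal $C_1>0$,
\begin{equation}\label{eq:cutoff}
\int_\Sigma|\nabla(\chi f)|^2\le(1+C_1\delta)^2\int_{\Sigma\setminus Z}|\nabla f|^2 .
\end{equation}

\medskip\noindent\textbf{Step 3: counting negative directions.}
Let $\mu':=(1+2C_1\delta)^{-2}\mathbf 1_{\{\chi=1\}}\,\mu$. Only finitely many components $\Omega$ meet the compact set $\{\chi=1\}$. For each one with $\mu'(\Omega)>0$, transport $\mu'|_\Omega$ to $\Sph^2$ by a conformal embedding of $\Omega$. The resulting density is bounded, because $\Omega\cap\{\chi=1\}$ is compact.

Apply Lemma~\ref{lem:sphere} to this density, pull the functions back to $\Omega$, and extend them by zero to the other components. The direct sum over all $\Omega$ is a space $F$ of functions on $\Sigma\setminus Z$ with $\dim F\ge\mu'(\Sigma)/8\pi$. Every nonzero $f\in F$ satisfies
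\[
\int_{\Sigma\setminus Z}|\nabla f|^2\le\int f^2\,d\mu'\qquad\text{and}\qquad\int f^2\,d\mu'>0 .
\]

Let $F_0\subset F$ consist of the functions with mean zero on every $B_l$. For nonzero $f\in F_0$, \eqref{eq:cutoff} gives
\[
\int_\Sigma|\nabla(\chi f)|^2\le(1+C_1\delta)^2\int f^2\,d\mu'<\int(\chi f)^2\,d\mu .
\]
Thus $Q_V$ is negative definite on $\chi F_0$, which has the same dimension as $F_0$. With \eqref{eq:mass}, we obtain
\[
I_V\ge\dim F_0\ge\frac{(1-C\delta)\,\mu(\Sigma)}{8\pi(1+2C_1\delta)^2}-C\gamma\delta^{-4}.
\]
For $\delta_0$ small, this rearranges to the stated inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:asymptotic}]
For $\gamma=0$ the inequality is that of \cite{KNPP21}. For $k\ge\gamma\ge1$, apply Proposition~\ref{prop:local} with $V=\lambda_k$ and $\delta=\delta_0(\gamma/k)^{1/5}$. Since $I_V\le k$, this gives
\[
\lambda_k\Area(\Sigma)\le8\pi k+C\gamma^{1/5}k^{4/5}.
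\]
In the other direction, Colbois and El Soufi \cite{CES03} proved that the supremum of $\lambda_k\Area$ over any conformal class is at least $8\pi k$. The asymptotic statement follows.
\end{proof}

\end{document}
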